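# The Segal conjecture for π-finite spaces, and when colimits are limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the $p$-complete spectrum of stable maps from a $p$-finite space to a π-finite space. We use this to disprove the bootstrap and height finiteness conjectures of Carmeli, Schlank and Yanovski. We also disprove, at height 2, Schlank's conjectural characterisation of $T(n)$-local spectra. For $MU$-linear categories we prove the first two conjectures, together with a higher form of the Garner–Schäppi duality criterion for biproducts.

## 1. Introduction

Garner and Schäppi [GS], extending Houston [Ho], showed that two test objects decide whether finite coproducts are products in a monoidal category whose tensor product preserves them: $0$ and $I+I$ must have duals. Higher semiadditivity [HL] asks when colimits indexed by spaces are limits.

Fix a prime $p$. A space is *π-finite* if it has finitely many components and finitely many nonzero homotopy groups, all finite. It is *$p$-finite* if these groups are also $p$-groups. An ∞-category is *$m$-semiadditive* if the norm map from colimit to limit is invertible over every $m$-truncated π-finite space. The main examples are the categories of $K(n)$-local and $T(n)$-local spectra, which are ∞-semiadditive [HL, CSY22].

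In such a category, each of these indexing spaces $A$ has a *cardinality* $|A|$, a natural endomorphism of the identity. An object has *height $n$* if it is $|B^kC_p|$-complete for $k<n$ and $|B^nC_p|$ acts invertibly on it. It has *height ∞* if it is $|B^kC_p|$-complete for all $k$ [CSY21].

Three conjectures express the expectation that all stable examples resemble the chromatic ones. In each, categories are presentable, stable and $p$-local.

* **Bootstrap** [CSY22, Conjecture 1.1.5 of the arXiv version]. Every 1-semiadditive category is ∞-semiadditive.
* **Height finiteness** [CSY21, §4.2]. An ∞-semiadditive category has no nonzero object of height ∞.
* **Schlank's conjecture** [My, Conjecture 1.2]. The category $\mathrm{Sp}_{T(n)}$ is the universal virtually $\mathbb F_p$-orientable category $\widehat{\mathcal Z}_n$ of height $n$.

### Previous results

Carmeli, Schlank and Yanovski proved the first two statements under a chromatic boundedness hypothesis [CSY21, Theorem E], recalled in §5.

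Let $\mathcal Z_n$ ("tsadi") be the universal presentable stable $p$-local ∞-semiadditive category of height $n$. Yuan [Yu] showed that $\mathcal Z_1\neq \mathrm{Sp}_{T(1)}$, by using the Segal conjecture to lift the $p$-complete sphere to $\mathcal Z_1$. Subramanian [Su] lifted many more spectra to $\mathcal Z_1$. Schlank's conjecture adds a hypothesis that excludes Yuan's example. Myers [My] gives evidence for it at height 1 and reports unpublished work of Burklund at that height. To my knowledge, no non-chromatic example was known above height 1.

The Segal conjecture computes stable maps out of $BG$, with target the sphere [Ca84] or the classifying space of another finite group [LMM]. There are also versions for smash powers [LNR, NS, BR, Ni]. Lee's theorem says that simply connected π-finite spaces have trivial stable cohomotopy (see [Yu, §1.1]). To reach higher heights we need higher homotopy groups in both source and target.

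### New results

Write $\mathbb S_p[B]=(\Sigma^\infty_+B)^\wedge_p$. A *monoid* means an $\mathbb E_\infty$-monoid in spaces. Let $K(M)=(M^{\mathrm{gp}})^\wedge_p$, regarded as a spectrum. Call $M$ *π-free* if it is free on a π-finite space.

**Theorem A.** *Let $A$ be a $p$-finite space and $M$ a local system of π-free monoids on $A$. Then the comparison map*
$$\gamma\colon K(\lim\nolimits_A M)\longrightarrow \lim\nolimits_A K(M)$$
*is an equivalence. In particular, if $A$ is connected and $B$ is π-finite, then*
$$\mathbb S_p[B]^A\simeq\bigoplus_{(H)\le \pi_1A}\mathbb S_p\big[\mathrm{Map}(A_H,B)_{hWH}\big].$$
*Here the sum is over conjugacy classes of subgroups, $A_H$ is the corresponding cover, and $WH$ is its deck group.*

Let $\mathcal Z^{[m]}$ be the universal presentable stable $p$-local $m$-semiadditive category, for $1\le m\le\infty$.

**Theorem B.** *For every $1\le n\le\infty$ there is an object $R_n\in\mathcal Z^{[\infty]}$ of height $n$ with underlying spectrum*
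$$\prod_Y\mathbb S_p[B\mathrm{Aut}(Y)],$$
*where $Y$ ranges over connected $(n-1)$-truncated $p$-finite spaces. Consequently:*

1. *the height finiteness conjecture is false;*
2. *$\mathcal Z_n\not\simeq\mathrm{Sp}_{T(n)}$ for every $1\le n<\infty$;*
3. *the cardinalities of the connected $p$-finite spaces are $\mathbb Z_{(p)}$-linearly independent in $\mathcal Z^{[\infty]}$.*

**Theorem C.** *For every $1\le m<\infty$, the $m$-semiadditive category $\mathcal Z^{[m]}$ is not $(m+1)$-semiadditive. Thus the bootstrap conjecture fails at every level.*

**Theorem D.** *The spectrum $\mathbb S_p[K(\mathbb Z,3)]$ underlies an $\mathbb F_p$-oriented commutative algebra in $\mathcal Z_2$. Hence Schlank's conjecture is false for $n=2$, at every prime.*

We do not decide Schlank's conjecture at other positive heights.

**Theorem E.** *Let $\mathcal C$ be a presentable stable $p$-local $MU$-linear ∞-category.*

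1. *If $\mathcal C$ is 1-semiadditive, then it is ∞-semiadditive and is the product of its subcategories of heights $n<\infty$.*
2. *If $\mathcal C$ is presentably symmetric monoidal over $\mathrm{Mod}_{MU}$, then it is ∞-semiadditive if and only if the single object $\mathbf 1[BC_p]$ is dualizable.*

**Sources of ideas.** Feeding a Segal conjecture into the $K$-theory of a category with $p$-finite colimits is Yuan's idea, and $R_1$ is his example. Our treatment of $A=BC_p$ is in the spirit of the deductions of the Sullivan conjecture from the Segal conjecture [Ca91, BS]. Lemma 2.2 is a convergence result of the kind studied in [Bo, Sh]. The proof of Theorem E uses an infinitary form of the argument in [GS] that a natural operation commutes with itself.

## 2. Proof of Theorem A

Write $C^*$ for mod $p$ cochains. We use two published results.

**(EM)** The functor $C^*$ takes finite limits of $p$-finite spaces to finite colimits of $\mathbb E_\infty$-$\mathbb F_p$-algebras. This is Eilenberg–Moore convergence [Dw], which applies because a finite $p$-group acts nilpotently on every $\mathbb F_p$-representation.

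**(T)** There is a natural map $X\to(X^{\otimes p})^{tC_p}$, the Tate diagonal, which is the canonical map for $X=\mathbb S$. It is a $p$-completion when $X$ is bounded below ([LNR]; [NS, Theorem III.1.7]).

### 2.1. Limits of free monoids

The free monoid $\mathrm{Fr}(B)=\coprod_d B^d_{h\Sigma_d}$ is the ∞-groupoid of finite sets with a map to $B$. We have $K(\mathrm{Fr}B)=\mathbb S_p[B]$. The space $B$ is the union of the indecomposable components of $\mathrm{Fr}(B)$. So every local system of free monoids on $A$ is $\mathrm{Fr}(B)$ for a local system of spaces $B$.

Let $A$ be π-finite, and let $E\to A$ be the total space of $B$. Then $\lim_A\mathrm{Fr}(B)$ is the ∞-groupoid of finite covers $X\to A$ with a lift $X\to E$. Decomposing $X$ into components gives
$$\lim\nolimits_A\mathrm{Fr}(B)=\mathrm{Fr}(\mathrm{Cov}(E)),\qquad \mathrm{Cov}(E)=\coprod_X(\lim\nolimits_XB)_{hW_X}.\tag{1}$$
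Here $X$ runs over the finitely many isomorphism classes of connected covers, and $W_X$ is the deck group. This shows that the second assertion of Theorem A follows from the first.

A limit of uniformly truncated spaces over $X$ can be computed on a finite skeleton of $X$. So $\lim_XB$ is π-finite, or $p$-finite, if the values of $B$ are. In particular, π-free monoids are closed under π-finite limits.

### 2.2. Three lemmas

**Lemma 2.1.** *Let $Z\to Z_i$ be a cone on a diagram of spaces. Suppose that all these spaces have degreewise finite mod $p$ cohomology, and that $\operatorname{colim}C^*(Z_i)\simeq C^*(Z)$ as $\mathbb F_p$-modules. Then $\mathbb S_p[Z]\simeq\lim\mathbb S_p[Z_i]$.*

*Proof.* Consider the spectra $T$ for which $T\otimes Z_+\to\lim (T\otimes Z_{i+})$ is an equivalence. They form a thick subcategory. It contains $\mathbb F_p$, by dualising the hypothesis, and so it contains every $\tau_{\le k}(\mathbb S/p)$.

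For any space $W$, connectivity gives $\mathbb S/p\otimes W_+\simeq\lim_k(\tau_{\le k}(\mathbb S/p)\otimes W_+)$. Hence the subcategory contains $\mathbb S/p$. This suffices, since both sides of the assertion are $p$-complete. ∎

**Lemma 2.2.** *Let $Z^\bullet$ be a cosimplicial space whose terms are $p$-finite and $m$-truncated for a fixed $m$. Then $\mathbb S_p[\operatorname{Tot}Z^\bullet]\simeq\operatorname{Tot}\mathbb S_p[Z^\bullet]$.*

*Proof.* Each $\operatorname{Tot}_kZ^\bullet$ is a finite limit, and equals $\operatorname{Tot}Z^\bullet$ for large $k$. So $\operatorname{Tot}Z^\bullet$ is $p$-finite, and (EM) gives
$$C^*(\operatorname{Tot}Z^\bullet)\simeq\operatorname*{colim}_k\operatorname*{colim}_{\Delta_{\le k}^{\mathrm{op}}}C^*(Z^\bullet)\simeq\operatorname*{colim}_{\Delta^{\mathrm{op}}}C^*(Z^\bullet)$$
in $\mathbb E_\infty$-algebras. The last colimit is sifted, so it is also the colimit of the underlying modules. Apply Lemma 2.1. ∎

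**Lemma 2.3.** *Let $\Gamma^\bullet$ be a cosimplicial set. Let $N^\bullet$ be a cosimplicial abelian group with decompositions $N^s=\bigoplus_{g\in\Gamma^s}N_g$ such that $\theta N_g\subseteq N_{\theta g}$ for every cosimplicial operator $\theta$. Suppose that $N_g=0$ for all $g\in(d^0)^s\Gamma^0$ and all $s\geq 0$. Then the cochain complex of $N^\bullet$ is acyclic.*

*Proof.* Define the *length* of $g\in\Gamma^s$ to be the least $\ell$ such that $g=(d^0)^jg'$, with $g'\in\Gamma^\ell$ and $j=s-\ell$. Only lengths $\ell\geq1$ contribute to $N$. Fix such a $g$.

For $i\le j$ we have $d^ig=(d^0)^{j+1}g'$. This has length $\ell$, because $d^0$ is injective.

For $i>j$ we have $d^ig=(d^0)^jd^ag'$ with $a=i-j\ge1$. We claim that this has length $\ell+1$. Since $\ell\ge1$, we can choose $b\ge1$ with $s^bd^a=\mathrm{id}$. If $d^ag'=d^0g''$, then $g'=s^bd^0g''=d^0s^{b-1}g''$, contradicting the minimality of $\ell$.

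Thus length filters the complex, and the filtration is finite in each degree. On the graded piece of length $\ell$, the differential in degree $\ell+j$ is $\partial=\sum_{i\le j}(-1)^id^i$.

In that degree put $h=(-1)^{j-1}s^{j-1}$ if $j\ge1$, and $h=0$ if $j=0$. This preserves length, since $s^{j-1}(d^0)^j=(d^0)^{j-1}$. The identities $s^jd^j=\mathrm{id}$ and $s^jd^i=d^is^{j-1}$ for $i<j$ give $h\partial+\partial h=\mathrm{id}$. So every graded piece is acyclic. ∎

### 2.3. The proof

Call $A$ *good* if Theorem A holds for all local systems on $A$.

**Step 1: reduction to $A=K(C_p,n)$.** Finite sets are good, because $K$ preserves finite products. Suppose $f\colon A\to A'$ is a map of $p$-finite spaces with good base and good fibres. By §2.1, $f_*M$ is a local system of π-free monoids. So
$$K(\lim\nolimits_{A'}f_*M)\simeq\lim\nolimits_{A'}K(f_*M)\simeq\lim\nolimits_{A'}f_*K(M),$$
and $A$ is good. Every connected $p$-finite space is built from the spaces $K(C_p,n)$, $n\ge1$, by finitely many fibrations. It therefore suffices to treat these.

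**Step 2: reduction to $p$-finite $B$.** Let $A$ be connected, and write $M=\mathrm{Fr}(B)$ with total space $E$.

Let $E'\to E$ be the cover given on each component by a Sylow $p$-subgroup of $\pi_1$, and let $B'$ be the corresponding local system. Pullback and projection give maps of local systems of monoids
$$\mathrm{Fr}(B)\to\mathrm{Fr}(B')\to\mathrm{Fr}(B).$$
We claim that the composite induces an equivalence on $\mathbb S_p[\mathrm{Cov}(E)]$.

Decompose $\mathrm{Cov}(E)=\coprod_d\mathrm{Cov}_d(E)$ by the degree of $X\to A$. The composite sends $X$ to $X\times_EE'$, whose components have degree at least that of $X$. It is therefore triangular. Its $d$-th diagonal block is transfer followed by projection for the finite cover $\mathrm{Cov}_d(E')\to\mathrm{Cov}_d(E)$.

The fibre of this cover over $X$ is the set of lifts of $X$ to $E'$. This is the fixed set of the $p$-group $\pi_1X$ on a set of order prime to $p$, so it has order prime to $p$. Each diagonal block is thus invertible on mod $p$ homology, which proves the claim.

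The same argument over a point of $A$ shows that the composite is an equivalence on each $\mathbb S_p[B_a]$. Hence $\gamma$ for $B$ is a retract of $\gamma$ for $B'$. We may assume that the fundamental groups of $E$ are $p$-groups.

Now localise the fibres of $E\to\tau_{\le1}E$ at $p$. This gives a map $E\to E''$ with $E''$ a $p$-finite space. Its fibres $L$ are simply connected and π-finite, with homotopy groups of order prime to $p$. Since $\mathrm{Map}(L,A)\simeq A$, the map $E\to A$ factors through $E''$.

The fibres of $\mathrm{Cov}(E)\to\mathrm{Cov}(E'')$ are spaces of sections of fibrations with fibre $L$ over connected $p$-finite spaces $X$. Since $H^i(X;\pi_jL)=0$ for $i>0$, these section spaces are nonempty and simply connected, with homotopy groups of order prime to $p$. Like $L$, they are mod $p$ acyclic. So replacing $E$ by $E''$ changes neither side of $\gamma$, and we may assume that $B$ has $p$-finite values.

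**Step 3: $A=BC_p$.** By (1), the comparison map is
$$\mathbb S_p[B^{hC_p}]\oplus\mathbb S_p[B_{hC_p}]\longrightarrow\mathbb S_p[B]^{hC_p}.\tag{2}$$
We have $B=\operatorname{Tot}\mathrm{Map}(C_p^{\bullet+1},B)$ as $C_p$-spaces. Homotopy fixed points preserve this limit. So do homotopy orbits, since the forgetful functor from spaces over $BC_p$ preserves weakly contractible limits.

By Lemma 2.2, both sides of (2) therefore preserve this totalisation. Its terms are coinduced, so we may assume that $B=Y^p$ with the cyclic action.

Before completion, the second component of (2) is a map $\mathbb S[B]_{hC_p}\to\mathbb S[B]^{hC_p}$ that is natural in all $C_p$-spaces $B$. Its source preserves colimits. For $B=C_p$ it is an equivalence: both sides are $\mathbb S$, and the generator goes to $\sum_{g\in C_p}g$. These properties characterise the assembly map of the target functor. The norm map has them too, so the two agree up to an automorphism of the source.

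It remains to show that the canonical map
$$\mathbb S[Y]=\mathbb S[(Y^p)^{hC_p}]\longrightarrow(\mathbb S[Y]^{\otimes p})^{tC_p}$$
is a $p$-adic equivalence. A natural transformation out of $Y\mapsto\mathbb S[Y]$ is determined by its value at a point. So this map is the Tate diagonal, and (T) applies.

By Step 1, $BG$ is now good for every finite $p$-group $G$.

**Step 4: $A=K(C_p,n)$ with $n\ge2$.** Let $V_\bullet$ be the simplicial $\mathbb F_p$-vector space corresponding to $\mathbb F_p[n-1]$ under Dold–Kan. Each $V_s$ is finite, $V_0=0$, and $A=|BV_\bullet|$. Put
$$Z^s=\lim\nolimits_{BV_s}B,\qquad F^s=K(\lim\nolimits_{BV_s}\mathrm{Fr}B).$$
Since each $BV_s$ is good, the target of $\gamma$ is $\operatorname{Tot}F^\bullet$. Since $A$ is simply connected, (1) identifies the source with $\mathbb S_p[\operatorname{Tot}Z^\bullet]$. So $\gamma$ is the composite
$$\mathbb S_p[\operatorname{Tot}Z^\bullet]\to\operatorname{Tot}\mathbb S_p[Z^\bullet]\to\operatorname{Tot}F^\bullet.$$
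The first map is an equivalence by Lemma 2.2. Let $Q^\bullet$ be the cofibre of $\mathbb S_p[Z^\bullet]\to F^\bullet$. By (1),
$$Q^s=\bigoplus_{H\subsetneq V_s}\mathbb S_p\big[(\lim\nolimits_{BH}B)_{hV_s/H}\big].$$

Let $\Gamma^s$ be the set of subgroups of $V_s$. Taking preimages makes $\Gamma^\bullet$ a cosimplicial set. As the groups are abelian, the pullback of $BH\to BV_s$ along $\varphi\colon V_{s'}\to V_s$ is a disjoint union of copies of $B\varphi^{-1}(H)$.

Thus $\pi_tQ^\bullet$ is graded by $\Gamma^\bullet$ as in Lemma 2.3. The only element of $(d^0)^s\Gamma^0$ is $V_s$, and its summand is zero. By that lemma, the Bousfield–Kan spectral sequence of $Q^\bullet$ has $E_2=0$. Hence the maps $\pi_*\operatorname{Tot}_{k+1}Q^\bullet\to\pi_*\operatorname{Tot}_kQ^\bullet$ vanish, and $\operatorname{Tot}Q^\bullet=0$. This proves Theorem A. ∎

## 3. Proofs of Theorems B and C

### 3.1. Background

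Let $\mathcal P_m$ be the ∞-category of $m$-truncated $p$-finite spaces, and put $\mathcal P=\mathcal P_\infty$. We use the following standard facts.

**(S1)** ([Ha], [CSY21, §5], [BMS], [Yu, §2].) The category $\mathcal Z^{[m]}$ consists of the functors $R\colon\mathrm{Span}(\mathcal P_m)\to\mathrm{Sp}_{(p)}$ satisfying the *Segal condition* $R(A)\simeq R(\mathrm{pt})^A$.

* Limits are pointwise, and the underlying spectrum functor $UR=R(\mathrm{pt})=\hom(\mathbf 1,R)$ is conservative.
* The cardinality $|A|$ acts on $UR$ through the span $\mathrm{pt}\leftarrow A\to\mathrm{pt}$.
* A lax symmetric monoidal Segal functor is a commutative algebra.
* The symmetric monoidal localisation $\mathcal Z_n$ is the full subcategory of height $n$ objects, in either $\mathcal Z^{[n]}$ or $\mathcal Z^{[\infty]}$.

**(S2)** ([Ha], [BMS, §5], [Yu, §2.4].) Let $\mathcal D$ be a small ∞-category with $\mathcal P_m$-indexed colimits. Restriction and left Kan extension make $A\mapsto\mathrm{Fun}(A,\mathcal D)^\simeq$ a functor from $\mathrm{Span}(\mathcal P_m)$ to monoids. This is natural for functors preserving those colimits. If $\mathcal D$ has a symmetric monoidal structure preserving them in each variable, the composite with $K$ is lax symmetric monoidal.

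**(S3)** ([CSY22, §3.2].) A limit-preserving functor between $m$-semiadditive categories preserves the cardinalities of $m$-truncated π-finite spaces.

### 3.2. A completed group completion

Let $M=\mathrm{Fr}(\coprod_{i\in I}B_i)$ with each $B_i$ connected, so that $\pi_0M=\mathbb N[I]$. For $J\subseteq I$, let $M_J\subseteq M$ be the union of the components in $\mathbb N[J]$.

Call a map of free monoids *proper* if, on $\pi_0$, each generator of the target occurs in the images of only finitely many generators of the source. Free monoids and proper maps form a subcategory $\mathcal F$ of monoids.

**Lemma 3.1.** *There is a functor $\widehat K\colon\mathcal F\to\mathrm{Sp}_{(p)}$, with a natural map $K\to\widehat K$, such that*
$$\widehat K(M)=\lim_{J\subseteq I\text{ cofinite}}K(M)/K(M_J)\simeq\prod_{i\in I}\mathbb S_p[B_i].$$
*The projections to $K(M)/K(M_J)$ are natural for proper maps of pairs.*

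*Proof.* Let $\widetilde{\mathcal F}$ be the ∞-category of pairs $(M,J)$ with $J$ cofinite. Its morphisms are the proper maps carrying $M_J$ into $M'_{J'}$. This is a condition on a map, so $\widetilde{\mathcal F}$ is a subcategory of the arrow category of monoids.

The projection $q\colon\widetilde{\mathcal F}\to\mathcal F$ is a cartesian fibration. Indeed, the pullback of $J'$ along $f$ is $\{i:f(i)\in\mathbb N[J']\}$, which is cofinite by properness.

Define $\widehat K$ to be the right Kan extension along $q$ of $(M,J)\mapsto K(M)/K(M_J)$. Right Kan extension along a cartesian fibration is computed by limits over the fibres, which gives the formula. The projections form the counit, and the map from $K$ comes from the universal property. ∎

### 3.3. The objects $R_n$

Fix $1\le n\le\infty$. The category $\mathcal P_{n-1}$ has all $\mathcal P$-indexed colimits: take the total space and truncate it. By (S2) we get a functor
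$$M_n(A)=\mathrm{Fun}(A,\mathcal P_{n-1})^\simeq$$
on $\mathrm{Span}(\mathcal P)$.

The points of $M_n(A)$ are maps $X\to A$ in $\mathcal P$ with $(n-1)$-truncated fibres, and $M_n(A)$ is free on those with $X$ connected. Restriction $f^*$ is pullback. The pushforward $f_!$ is composition followed by fibrewise truncation. In particular
$$M_n(\mathrm{pt})=\mathrm{Fr}\Big(\coprod_YB\mathrm{Aut}(Y)\Big),$$
with $Y$ as in Theorem B. Each $B\mathrm{Aut}(Y)$ is π-finite.

For connected $X\in\mathcal P$, define the *weight*
$$w(X)=\sum_{i\ge1}i\log_p|\pi_iX|.$$
There are finitely many $X$ of bounded weight, and each has finitely many homotopy classes of maps to $A$. So $\pi_0M_n(A)$ has finitely many generators of bounded weight.

**Lemma 3.2.** *The functor $M_n$ takes values in $\mathcal F$.*

*Proof.* Fix $f\colon A\to A'$. It suffices to bound $w(X)-w(X')$ in terms of $f$ alone, whenever $X$ is connected and $X'$ is a component of $f^*X$ or $f_!X$.

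For $f^*$, the long exact sequence gives $|\pi_iX|\le|\pi_iX'|\cdot|\pi_{i-1}F|$, where $F$ is a fibre of $f$.

For $f_!$, we have $\pi_iX\cong\pi_iX'$ when $i<n$, and $\pi_iX$ injects into $\pi_iA$ when $i\ge n$.

Both estimates give the required bound. ∎

Define $R_n=\widehat K\circ M_n$. Its value at a point is the spectrum in Theorem B.

**Proposition 3.3.** *The functor $R_n$ satisfies the Segal condition.*

*Proof.* By Lemma 3.1, $R_n$ takes finite disjoint unions to products. So let $A$ be connected. Write $M=M_n(\mathrm{pt})$, so that $M_n(A)=M^A$.

If $X$ is connected, all components of all fibres of $X\to A$ are equivalent to a single space $Y$. Call $Y$ the *type* of $X$. For a set $J$ of types, $(M_J)^A$ is the submonoid of $M^A$ generated by the connected $X$ with type in $J$.

Let $J$ be cofinite, with complement $J^c$. Then $M_{J^c}$ is π-free. By (1), only finitely many generators of $\pi_0(M^A)$ have type in $J^c$. Every generator has some type, so the submonoids $(M_J)^A$ are cofinal in the limit defining $\widehat K(M^A)$.

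By the naturality in Lemma 3.1, the Segal map is therefore the limit over $J$ of the maps
$$K(M^A)/K((M_J)^A)\longrightarrow\big(K(M)/K(M_J)\big)^A.$$
Since $M=M_J\times M_{J^c}$, each of these is the comparison map $K((M_{J^c})^A)\to K(M_{J^c})^A$. It is an equivalence by Theorem A. ∎

*Proof of Theorem B.* The cardinality $|A|$ acts on $UR_n$ by applying $\widehat K$ to the endomorphism $Y\mapsto\tau_{\le n-1}(A)\times Y$ of $M$. For $n<\infty$ and $A=B^nC_p$ this is the identity. So $|B^nC_p|$ is invertible on $R_n$.

An object $R$ is complete for a natural endomorphism $\alpha$ if the tower $\cdots\xrightarrow{\alpha}R\xrightarrow{\alpha}R$ has limit zero. By (S1), this can be checked on $UR$. It holds for $R_n$ and $\alpha=|C_p|=p$, since $UR_n$ is $p$-complete.

Now let $\alpha=|B^kC_p|$ with $1\le k<n$. This raises weights by $k$. Put $J_N=\{Y:w(Y)>N\}$. Then $\alpha$ preserves each $M_{J_N}$, and $\alpha^{N+1}$ carries $M$ into $M_{J_N}$. So $\alpha$ acts nilpotently on each term of
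$$UR_n=\lim_NK(M)/K(M_{J_N}).$$
Interchanging limits shows that $R_n$ is $\alpha$-complete. Thus $R_n$ has height $n$, and $R_\infty\ne0$ proves assertion 1.

The factor $Y=\mathrm{pt}$ makes $\mathbb S_p$ a retract of $UR_n$. The spectrum $\mathbb S_p$ is not $T(n)$-local, since $\hom(F,\mathbb S_p)\neq0$ for a finite complex $F$ of type $n+1$. All mapping spectra in $\mathrm{Sp}_{T(n)}$ are $T(n)$-local, so assertion 2 follows.

Finally, $\pi_0UR_\infty=\prod_Y\mathbb Z_p\cdot[Y]$, and $|A|\cdot[\mathrm{pt}]=[A]$ for connected $A$. This proves assertion 3. ∎

*Proof of Theorem C.* Let $\rho\colon\mathcal Z^{[\infty]}\to\mathcal Z^{[m]}$ be restriction. It preserves limits.

The inclusion $\mathcal P_m\subseteq\mathcal P$ preserves $\mathcal P_m$-indexed colimits. By (S2), it gives a map $M_{m+1}\to M_\infty$ of functors on $\mathrm{Span}(\mathcal P_m)$. Its components are inclusions of generators, hence proper. Applying $\widehat K$ gives a morphism
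$$\iota\colon\rho R_{m+1}\to\rho R_\infty\qquad\text{with}\qquad\iota[\mathrm{pt}]=[\mathrm{pt}].$$

Suppose that $\mathcal Z^{[m]}$ is $(m+1)$-semiadditive, and let $A=B^{m+1}C_p$. Then $\iota$ commutes with the natural endomorphism $|A|$. By (S3), this endomorphism acts on $\rho R_{m+1}$ and $\rho R_\infty$ as computed above. Hence
$$[\mathrm{pt}]=\iota(|A|\cdot[\mathrm{pt}])=|A|\cdot\iota[\mathrm{pt}]=[A]$$
in $\prod_Y\mathbb Z_p\cdot[Y]$. This is a contradiction. ∎

## 4. Proof of Theorem D

We recall the definitions from [BCSY] and [My, §2.2]. Let $R\in\mathrm{CAlg}(\mathcal Z_n)$, and let $\omega\colon\Sigma^n\mathbb F_p\to R^\times$ be a map of spectra.

Let $P$ be an $\mathbb F_p$-module with finite homotopy groups concentrated in degrees $[0,n]$. Put $A=\Omega^\infty P$ and $A'=\Omega^\infty\Sigma^nP^\vee$. These spaces have a pairing $\langle-,-\rangle\colon A\times A'\to B^nC_p$. The *Fourier transform* $R[A]\to R^{A'}$ is, as a map of $R$-modules, the one with kernel $\omega\langle x,y\rangle\in\pi_0R(A\times A')$.

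The map $\omega$ is an *$\mathbb F_p$-orientation* if all these transforms are invertible. Direct sums of modules give tensor products of transforms, so it suffices to check $P=\Sigma^j\mathbb F_p$ for $0\le j\le n$. The category $\widehat{\mathcal Z}_n$ is the Bousfield localisation of $\mathcal Z_n$ at the universal oriented algebra.

### 4.1. Finite semisimple categories

Let $\mathcal V$ be the $(2,1)$-category of finite semisimple $\mathbb C$-linear categories and linear functors, with the Deligne tensor product. Its objects are the categories $\mathrm{Vect}^d$. Under direct sum,
$$\mathcal V^\simeq=\mathrm{Fr}(B),\qquad B=B^2\mathbb C^\times,$$
where $\mathbb C^\times$ is discrete.

Ind-completion embeds $\mathcal V$ fully and symmetric monoidally in compactly generated $\mathbb C$-linear categories, with functors preserving colimits and compact objects. There, colimits indexed by spaces are preserved by tensor products and agree with the limits of the underlying categories.

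We claim that $\mathcal V$ is closed under $\mathcal P$-indexed colimits. A local system on $A\in\mathcal P$ is a finite cover $X\to A$ with a map $\alpha\colon X\to B$. Its limit is the category of $\alpha$-twisted local systems of vector spaces on $X$. A component of $X$ contributes zero if $\alpha$ is nontrivial on $\pi_2$. Otherwise it contributes the modules over a twisted group algebra of $\pi_1$, which is semisimple by Maschke's theorem. This proves the claim.

By (S2), we obtain a lax symmetric monoidal functor on $\mathrm{Span}(\mathcal P_2)$:
$$R(A)=K(\mathrm{Fun}(A,\mathcal V)^\simeq).$$
The exponential sequence gives a map $B\to K(\mathbb Z,3)$ with mod $p$ acyclic fibre $K(\mathbb C,2)$. So $R(\mathrm{pt})=\mathbb S_p[K(\mathbb Z,3)]$.

### 4.2. The Segal condition

We must show that $\gamma$ is an equivalence for the constant local system $\mathrm{Fr}(B)$. Since $B$ is not π-finite, we approximate it by the tower $B_r=K(\mathbb Z/p^r,3)$.

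Let $X$ be pointed, connected and $p$-finite. Then $B^X=B\times\mathrm{Map}_*(X,B)$, compatibly with the same splittings for the $B_r$. We compare the two factors separately.

* The Cartan–Serre computation gives $H^*(B;\mathbb F_p)=H^*(K(\mathbb Z,3);\mathbb F_p)=\operatorname{colim}_rH^*(B_r;\mathbb F_p)$.
* The groups $\widetilde H^i(X;\mathbb Z)$ are finite $p$-groups. So $\mathrm{Map}_*(X,B)=\mathrm{Map}_*(X,K(\mathbb Z,3))$, and this $p$-finite space is pro-equivalent to the tower $\mathrm{Map}_*(X,B_r)$.

By the Künneth theorem, the cone $B^X\to B_r^X$ satisfies the hypothesis of Lemma 2.1. By the Serre spectral sequence, so does the cone $(B^X)_{hW_X}\to(B_r^X)_{hW_X}$.

By (1), the map $\gamma$ for $B$ is therefore the limit of the maps $\gamma$ for the $B_r$. These are equivalences by Theorem A. Thus $R\in\mathrm{CAlg}(\mathcal Z^{[2]})$.

In $\pi_0UR=\mathbb Z_p$ we have
$$|C_p|=p,\qquad|BC_p|=[\mathrm{Rep}(C_p)]=p,\qquad|B^2C_p|=[\mathrm{Vect}]=1.$$
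Since $UR$ is $p$-complete, $R$ has height 2.

### 4.3. The orientation

The Picard spectrum of $\mathcal V$ is $\Sigma^2\mathbb C^\times$. So a primitive $p$-th root of unity gives a map
$$\omega\colon\Sigma^2\mathbb F_p\to\Sigma^2\mathbb C^\times\to R^\times.$$
That this is an orientation is a form of the categorified Fourier duality of [BCSY, §5]. We check it directly.

Let $A=B^jC_p$ and $A'=B^{2-j}C_p$, and let $e\colon\mathrm{pt}\to A$ be the base point. We claim that
$$\operatorname*{colim}_{y\in A'}\omega\langle x,y\rangle\simeq(e_!\mathbf 1)(x)\tag{3}$$
as $\mathcal V$-valued local systems in $x\in A$.

* For $j=0$, §4.1 shows that the left side is $\mathrm{Vect}$ when $x=0$, and is zero otherwise.
* For $j=1$, the fibre of the left side is $\mathrm{Rep}(C_p)$. A generator of $\pi_1A$ acts by tensoring with a faithful character, so $\pi_1A$ permutes the simple objects freely and transitively. The associated cover is therefore $e$, and the local system is $e_!\mathbf 1$.
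* For $j=2$, local systems on $A$ are classified by finite multisets of characters of $\pi_2A$. The left side contains each character once. The right side has fibre $\mathrm{Rep}(C_p)$, of rank $p$. By the projection formula it is unchanged by tensoring with any character, so it too contains each character once.

Identify $R[A]\simeq R^A$ and $R[A']\simeq R^{A'}$ by the norm maps. Composition of $R$-linear maps then becomes convolution of kernels, and the identity has kernel $\Delta_!1$. By (3) and base change,
$$\int_{y\in A'}\omega\langle x,y\rangle\,\omega\langle-z,y\rangle=(e_!1)(x-z)=(\Delta_!1)(x,z).$$
So the kernel $\omega\langle-z,y\rangle$ gives a left inverse to the Fourier transform. Exchanging $A$ and $A'$ shows that it is also a right inverse. Hence $\omega$ is an orientation.

It follows that $R$ is an algebra over the universal oriented algebra, and so lies in $\widehat{\mathcal Z}_2$. Thus $UR$ is a mapping spectrum in $\widehat{\mathcal Z}_2$. It has $\mathbb S_p$ as a retract, so it is not $T(2)$-local. Therefore $\widehat{\mathcal Z}_2\not\simeq\mathrm{Sp}_{T(2)}$. ∎

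## 5. Proof of Theorem E

Let $\mathcal C_{\infty^{\mathrm{st}}}$ be the right orthogonal of those objects of $\mathcal C$ that are killed by tensoring with some nonzero finite $p$-local spectrum. By [CSY21, Theorem E], the conclusion of part 1 holds for any presentable stable $p$-local 1-semiadditive $\mathcal C$ with $\mathcal C_{\infty^{\mathrm{st}}}=0$. We show that $MU$-linearity forces this vanishing.

**Lemma 5.1.** *Let $N$ be an abelian group and $\nu\colon N^{\mathbb N}\to N$ a homomorphism. Suppose that $\nu_i\nu_jz_{ij}=\nu_j\nu_iz_{ij}$ for every double sequence, where the subscript names the variable to which $\nu$ is applied. Put*
$$t_k(z)=\nu(\underbrace{0,\dots,0}_{k},z,z,\dots).$$
*If every $t_k$ is surjective, then $N=0$.*

*Proof.* Put $e_k=t_k-t_{k+1}$. Given a sequence $(h_i)$, set $z_{ij}=h_i$ for $i\le j$, and $z_{ij}=0$ otherwise. The hypothesis gives $\nu_i(t_ih_i)=\nu_j(\sum_{i\le j}e_ih_i)$. So $\nu$ kills the sequence
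$$y_j=t_jh_j-\sum_{i\le j}e_ih_i=t_{j+1}h_j-\sum_{i<j}e_ih_i.$$
Every sequence $(y_j)$ has this form, since we can solve recursively for $h_j$. So $\nu=0$. As $t_0$ is surjective, $N=0$. ∎

*Proof of part 1.* Write the $p$-series of $MU$ as $[p](x)=\sum_{k\ge0}a_kx^{k+1}$. For $Y\in\mathcal C$, define the natural map
$$\nu_Y\colon\prod_kY\xrightarrow{(a_k)}\prod_k\Sigma^{-2k}Y\simeq Y^{\mathbb{CP}^\infty}\to Y^{BC_p}\xrightarrow{\mathrm{Nm}^{-1}}Y[BC_p]\to Y.$$

The class $\sum a_kx^k\in MU^0(BC_p)$ is the transfer of $1$ from the trivial subgroup [Qu, §4]. So the restriction of $\prod_kY\to Y^{BC_p}$ to the diagonal is the transfer, which is the composite $Y\to Y[BC_p]\xrightarrow{\mathrm{Nm}}Y^{BC_p}$. Hence $\nu_Y$ restricts to the identity on the diagonal.

Naturality with respect to the projections shows that $\nu_{\prod Y}$ acts coordinatewise. Naturality with respect to $\nu_Y$ itself then shows that the two iterated maps $\prod_i\prod_jY\to Y$ agree.

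Let $H=\hom(Y,Y)$, an $MU$-module. We have shown that $\nu_Y$ gives an operation on $N=\pi_0H$ satisfying the interchange law of Lemma 5.1. The map $t_k$ is induced by the endomorphism
$$1-\sum_{i<k}a_ic_i$$
of $H$. Here $c_i\colon\Sigma^{-2i}H\to H$ is the $MU$-module map induced by the $i$-th factor of $Y^{\mathbb{CP}^\infty}\to Y$.

Now let $Y\in\mathcal C_{\infty^{\mathrm{st}}}$. If $p^r>i+1$, then $a_i$ lies $p$-locally in the ideal $(p,v_1,\dots,v_{r-1})$. So a generalised Moore spectrum of type $r$ [HS] kills $Y[a_i^{-1}]$. Therefore $\hom(Y[a_i^{-1}],Y)=0$, which says that $H$ is $a_i$-complete.

On the homotopy groups of $H/(a_0,\dots,a_{k-1})$, each $a_i$ with $i<k$ acts nilpotently and commutes with all the $c_j$. So $\sum_{i<k}a_ic_i$ acts nilpotently there, and $1-\sum_{i<k}a_ic_i$ acts invertibly. By completeness, the latter is invertible on $H$.

Lemma 5.1 now gives $\pi_0\hom(Y,Y)=0$, so $Y=0$. ∎

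*Proof of part 2.* If $\mathcal C$ is 1-semiadditive, then $\mathbf 1[BC_p]$ is dualizable [CSY22, §3.3].

Conversely, suppose that $\mathbf 1[BC_p]$ is dualizable. Let $O=\mathbf 1^{BC_p}$. Let $x\in\pi_{-2}O$ be the Euler class of a faithful character $L$, and put $T=O[x^{-1}]$.

Dualizability gives an equivalence of algebras $T\otimes O\simeq T^{BC_p}$. The class $x\otimes1-1\otimes x$ restricts at the base point of $BC_p$ to the unit $x$ of $\pi_*T$. Since $BC_p$ is connected, this class is invertible. But the multiplication map $T\otimes O\to T$ sends it to zero. So $T=0$.

For any $X\in\mathcal C^{BC_p}$, the Thom isomorphism now gives
$$X^{tC_p}=\operatorname*{colim}_k(S^{kL}\otimes X)^{hC_p}=T\otimes_OX^{hC_p}=0.$$
Thus all norm maps over $BC_p$ are invertible. For a presentable stable $p$-local category, this implies 1-semiadditivity [HL, §4.4]. Part 1 completes the proof. ∎

By Theorem C, neither part of Theorem E holds without $MU$-linearity.

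## References

[BCSY] T. Barthel, S. Carmeli, T. Schlank, L. Yanovski, *The chromatic Fourier transform*, arXiv:2210.12822.

[BMS] S. Ben-Moshe, T. Schlank, *Higher semiadditive algebraic K-theory and redshift*, arXiv:2111.10203.

[Bo] A. K. Bousfield, *On the homology spectral sequence of a cosimplicial space*, Amer. J. Math. 109 (1987).

[BR] H. Bergsaker, J. Rognes, *The Segal conjecture for smash powers*, J. Topol. 16 (2023).

[BS] R. Burklund, V. Subramanian, *Fixed points via tilting*, arXiv:2611.01985.

[Ca84] G. Carlsson, *Equivariant stable homotopy and Segal's Burnside ring conjecture*, Ann. of Math. 120 (1984).

[Ca91] G. Carlsson, *Equivariant stable homotopy and Sullivan's conjecture*, Invent. Math. 103 (1991).

[CSY21] S. Carmeli, T. Schlank, L. Yanovski, *Ambidexterity and height*, Adv. Math. 385 (2021).

[CSY22] S. Carmeli, T. Schlank, L. Yanovski, *Ambidexterity in chromatic homotopy theory*, Invent. Math. 228 (2022).

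[Dw] W. Dwyer, *Strong convergence of the Eilenberg–Moore spectral sequence*, Topology 13 (1974).

[GS] R. Garner, D. Schäppi, *When coproducts are biproducts*, Math. Proc. Cambridge Philos. Soc. 161 (2016).

[Ha] Y. Harpaz, *Ambidexterity and the universality of finite spans*, Proc. London Math. Soc. 121 (2020).

[HL] M. Hopkins, J. Lurie, *Ambidexterity in K(n)-local stable homotopy theory*, preprint (2013).

[Ho] R. Houston, *Finite products are biproducts in a compact closed category*, J. Pure Appl. Algebra 212 (2008).

[HS] M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory II*, Ann. of Math. 148 (1998).

[LMM] L. G. Lewis, J. P. May, J. McClure, *Classifying G-spaces and the Segal conjecture*, CMS Conf. Proc. 2 (1982).

[LNR] S. Lunøe-Nielsen, J. Rognes, *The topological Singer construction*, Doc. Math. 17 (2012).

[My] B. Myers, *Semiadditive power operations in chromatic height 1*, arXiv:2610.34992.

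[Ni] T. Nikolaus, *The generalized Segal conjecture and the coalgebraic Frobenius*, arXiv:2611.33372.

[NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).

[Qu] D. Quillen, *Elementary proofs of some results of cobordism theory using Steenrod operations*, Adv. Math. 7 (1971).

[Sh] B. Shipley, *Convergence of the homology spectral sequence of a cosimplicial space*, Amer. J. Math. 118 (1996).

[Su] V. Subramanian, *The Segal conjecture for large objects and semiadditive lifts*, arXiv:2610.40209.

[Yu] A. Yuan, *The sphere of semiadditive height 1*, arXiv:2208.12844.
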